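\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{Pollicott--Ruelle resonances in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Ruelle zeta function of a locally maximal hyperbolic set of a smoothing semiflow on a Hilbert space is meromorphic in the whole complex plane. This answers Smale's question for parabolic equations, among them the Navier--Stokes and Kuramoto--Sivashinsky equations. No inertial manifold and no analyticity are assumed. The associated periodic orbit determinant is entire. Its zeros, the Pollicott--Ruelle resonances, contain the poles of Laplace transforms of correlations and are limits of the resonances of finite dimensional truncations.
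\end{abstract}

\maketitle
\addtocounter{section}{1}

Smale~\cite{Sm} asked whether the zeta function built from the periods of an Axiom~A flow is meromorphic in $\CC$. For smooth flows on finite dimensional manifolds the answer is positive. This was proved for Anosov flows by Giulietti--Liverani--Pollicott~\cite{GLP} and Dyatlov--Zworski~\cite{DZ}, and for general locally maximal hyperbolic sets by Dyatlov--Guillarmou~\cite{DG,DG2}. The zeros and poles are \emph{Pollicott--Ruelle resonances}, the complex frequencies which govern decay of correlations.

The same objects are used for systems to which these theorems do not apply. The periodic orbit approach to turbulence~\cite{CE,CCP} computes escape rates and averages for dissipative partial differential equations from the zeros of an infinite product over closed orbits. This paper develops the theory in that setting. For a hyperbolic set of a smoothing semiflow we prove that:
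\begin{itemize}
\item the periodic orbit determinant is entire (Theorem~\ref{t:det});
\item Laplace transforms of correlations are meromorphic in $\CC$, with poles only at the zeros of the determinant (Theorem~\ref{t:cor});
\item the Ruelle zeta function is meromorphic in $\CC$ (Theorem~\ref{t:zeta});
\item the resonances of Galerkin-type approximations converge to those of the full equation (Theorem~\ref{t:approx}).
\end{itemize}

Here are the assumptions. The first two hold for semilinear parabolic equations in a scale of Sobolev spaces, see~\S\ref{s:parabolic}.
\begin{enumerate}
\item[\textbf{(A1)}] $\HH_+\subset\HH\subset\HH_-$ are separable real Hilbert spaces and both inclusions are Hilbert--Schmidt. The norms are $|\cdot|_+$, $|\cdot|$, $|\cdot|_-$.
\item[\textbf{(A2)}] $\varphi^t$, $t>0$, is a local semiflow on $\HH_-$ with open domain $\mathcal D\subset(0,\infty)\times\HH_-$, and $(t,u)\mapsto\varphi^t(u)$ is a $C^\infty$ map $\mathcal D\to\HH_+$.
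\item[\textbf{(A3)}] $K\subset\HH_+$ is compact, each $\varphi^t$ maps $K$ bijectively onto itself, and the velocity $\dot p$ of the resulting flow is nonzero at each $p\in K$. For some $\varepsilon_0>0$, every complete trajectory staying within $\HH$-distance $\varepsilon_0$ of $K$ lies in $K$.
\item[\textbf{(A4)}] There is a splitting $\HH=\RR\dot p\oplus E_u(p)\oplus E_s(p)$, $p\in K$, with norm continuous projections. The map $d\varphi^t(p)$ sends $E_u(p)$ onto $E_u(\varphi^tp)$ and $E_s(p)$ into $E_s(\varphi^tp)$. For some $C,\beta>0$ and all $t\geq1$,
$$
|d\varphi^t\xi|\geq C^{-1}e^{\beta t}|\xi|\quad(\xi\in E_u),\qquad
|d\varphi^t\xi|\leq Ce^{-\beta t}|\xi|\quad(\xi\in E_s).
$$
\end{enumerate}
The operators $d\varphi^t$ are of trace class on $\HH$, so $E_u$ is finite dimensional. Splitting $K$ into finitely many pieces, we take $m:=\dim E_u$ constant. Put
$$
\NN_\varepsilon:=\{u\in\HH\mid\dist(u,K)<\varepsilon\},\qquad\OO:=\NN_{\varepsilon_0}.
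$$
We decrease $\varepsilon_0$ so that $\varphi^2$ is defined on the closure of $\OO$ in $\HH_-$.

\smallsection{The determinant}
Let $\gamma$ run over the closed trajectories in $K$, with iterates counted separately. Denote the period by $T_\gamma$ and the primitive period by $T^\sharp_\gamma$. The linearized Poincar\'e map $P_\gamma$ is the operator induced by $d\varphi^{T_\gamma}(p)$ on $\HH/\RR\dot p$, where $p\in\gamma$. By (A4) the Fredholm determinant $\det(I-P_\gamma)$ is nonzero. For a potential $V\in C^\infty(\HH;\CC)$ and $\Re\lambda\gg1$, set
\begin{equation}\label{e:d}
d_V(\lambda):=\exp\bigg(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,
\frac{e^{-\lambda T_\gamma-\int_\gamma V}}{|\det(I-P_\gamma)|}\bigg).
\end{equation}

\begin{theo}\label{t:det}
Under {\rm(A1)--(A4)}, $d_V$ extends to an entire function.
\end{theo}

We call the zeros of $d_V$ the Pollicott--Ruelle resonances. In finite dimensions these are the resonances of~\cite{DG} for the transport of densities, by~\cite[Theorem~4]{DG}.

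\smallsection{Correlations}
There is no Lebesgue measure on $\HH$, so we distribute the initial data on a disc transversal to the stable directions. Let $\iota:\RR^m\to\HH$ be smooth, with $p=\iota(0)\in K$ and $d\iota(0)\RR^m$ complementary to $\RR\dot p\oplus E_s(p)$. For $a\in C_0^\infty(\RR^m)$, $f\in C^\infty(\HH)$, and $t\geq1$, put
$$
C(t):=\int_{S_t}f(\varphi^t(\iota(x)))\,a(x)\,dx,\qquad
S_t:=\{x\mid\varphi^s(\iota(x))\in\OO\text{ for }1\leq s\leq t\}.
$$
Thus trajectories are discarded once they leave $\OO$. Write $d$ for $d_V$ with $V=0$.

\begin{theo}\label{t:cor}
If $f$ is supported sufficiently close to $K$, and $a$ sufficiently close to $0$, then
$$
\lambda\mapsto d(\lambda)\int_1^\infty e^{-\lambda t}C(t)\,dt
$$
extends to an entire function. In particular the Laplace transform of $C$ is meromorphic in $\CC$, and its poles are resonances.
\end{theo}

\smallsection{Ruelle zeta function}
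Consider the product over primitive closed trajectories in $K$,
$$
\zeta_V(\lambda):=\prod_{\gamma\text{ primitive}}\big(1-e^{-\lambda T_\gamma-\int_\gamma V}\big),\qquad\Re\lambda\gg1.
$$

\begin{theo}\label{t:zeta}
Under {\rm(A1)--(A4)}, $\zeta_V$ extends meromorphically to $\CC$.
\end{theo}

No orientability of $E_u$ is required.

\smallsection{Finite dimensional truncations}
Let $\varphi_N^t$ be semiflows satisfying (A2). We do not ask that $\varphi^t_N$ tend to the identity as $t\to0$. Thus $\varphi^t_N$ may be a projection followed by the flow of a Galerkin system. Write $\varphi_N\to\varphi$ if, on each compact subset of $\mathcal D$, the maps $\varphi_N$ are eventually defined and converge to $\varphi$ uniformly with all derivatives, as maps into $\HH_+$.

\begin{theo}\label{t:approx}
Suppose $\varphi_N\to\varphi$. Define $d_{V,N}$ by~\eqref{e:d}, using the closed trajectories of $\varphi_N$ contained in $\OO$. Then $d_{V,N}$ is entire for large $N$, and $d_{V,N}\to d_V$ locally uniformly on $\CC$. In particular the resonances converge, with multiplicities.
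\end{theo}

\smallsection{Motivation and discussion}
The determinant~\eqref{e:d} is the spectral determinant of Cvitanovi\'c--Eckhardt~\cite{CE}. Christiansen--Cvitanovi\'c--Putkaradze~\cite{CCP} carried out periodic orbit computations for a Galerkin truncation of the Kuramoto--Sivashinsky equation. For hyperbolic sets, Theorems~\ref{t:det} and~\ref{t:approx} show that the determinant exists for the full equation and that such truncations approximate it. Hyperbolic sets of semiflows arise from transverse homoclinic orbits, see Hale--Lin~\cite{HL}. Lian--Young~\cite{LY} construct horseshoes from ergodic measures with positive entropy and a single zero Lyapunov exponent.

The results do not follow from the finite dimensional theory by restriction to an invariant manifold. Attractors of parabolic equations need not lie in any finite dimensional Lipschitz manifold~\cite{EKZ}. When an inertial manifold exists it may have little smoothness~\cite{CLS}, whereas continuation to all of $\CC$ uses derivatives of every order. Even a single closed orbit has many more resonances than it would in finite dimensions, see~\S\ref{s:basic}.

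We do not prove that any particular turbulent attractor is hyperbolic, and we do not prove a spectral gap.

\smallsection{Previous work and methods of the proofs}
For analytic flows, meromorphic continuation is due to Ruelle~\cite{Ru}, Rugh~\cite{Rugh}, and Fried~\cite{Fr}. Mayer~\cite{Ma} studied nuclear composition operators associated with holomorphic contractions of Banach spaces. Symbolic dynamics with H\"older data gives continuation to a strip~\cite{Po}. For smooth flows, besides the papers cited above, we mention the nonorientable case~\cite{BWS} and recent bounds on the number of resonances of Gevrey flows~\cite{Je}. The results for smooth flows rest on distributions on a finite dimensional manifold, and their estimates depend on the dimension.

Our proof has three steps.

First, we replace the semiflow by a finite collection of maps in \emph{cross form}. These express the incoming unstable coordinate and the outgoing stable coordinate through the other two, as in~\cite{Rugh,Fr}. In this form every map is a contraction and invertibility plays no role. We use no Markov partition. Instead we mark the crossings of a system of sections at random, so that each closed orbit is counted with total probability one. This adapts to flows the use of partitions of unity in~\cite{Ru2}.

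Second, we grow a closed orbit from its middle in both directions and close it only at the end. This turns the logarithmic derivative of the determinant into a matrix element of the resolvent of an operator acting on functions of graphs. That operator is quasicompact, with constants independent of the dimension. Writing a trace as a matrix element for the product of a map with its inverse is an idea of Liverani and Liverani--Tsujii~\cite{Li,LT}. Our norms, which balance transversal derivatives against regularity of test functions, are modelled on those of Gou\"ezel--Liverani~\cite{GL}.

Third, we approximate by finite dimensional horseshoes. Their determinants are entire by~\cite{DG}, and the second step shows that they form a normal family. The zeta function is a quotient of two such determinants, by a version of Ruelle's exterior algebra identity~\cite{Ru}.

\smallsection{Structure of the paper}
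Section~\ref{s:dyn} introduces cross systems and the coding. Section~\ref{s:an} contains the main estimate. In Section~\ref{s:det} we prove that the determinants of every cross system are entire (Theorem~\ref{t:cross}). Theorems~\ref{t:det}--\ref{t:approx} are deduced in Section~\ref{s:proofs}, and Section~\ref{s:ex} contains examples.

\section{Dynamical preliminaries}\label{s:dyn}

\subsection{Cross systems}\label{s:cross}

A \emph{scaled space} is a real Banach space $E$ whose norm is equivalent to a separable Hilbert norm, together with a Hilbert space $E^+\subset E$ and a Hilbert norm $|\cdot|_-$ on $E$. We require the identity maps $E^+\to E$ and $E\to(E,|\cdot|_-)$ to be Hilbert--Schmidt. Products carry the maximum norm, and $B_E$ is the open unit ball.

For a smooth map $f:B_E\to F$ put $|f|_k:=\max_{j\leq k}\sup\|D^jf\|$. Define $|f|^+_k$ in the same way, but with directions measured in $|\cdot|_-$ and values measured in $F^+$. For scalar functions we take $F^+=F=\CC$. We use two facts.
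\begin{enumerate}
\item[(F1)] A linear map which is bounded from $(E,|\cdot|_-)$ to $F^+$ is of trace class from $E$ to $F$, with a corresponding bound on its trace norm.
\item[(F2)] A set which is bounded for $|\cdot|^+_{k+1}$ is precompact for $|\cdot|_k$.
\end{enumerate}
The first holds because such a map factors through two Hilbert--Schmidt maps. For the second, note that $B_E$ is totally bounded for $|\cdot|_-$. The maps $(z,h_1,\dots,h_j)\mapsto D^jf(z)[h_1,\dots,h_j]$, $j\leq k$, are uniformly Lipschitz on $B_E^{j+1}$ for this norm, and take values in a compact subset of $F$. So the Arzel\`a--Ascoli theorem applies.

\begin{defi}
A \emph{cross system} consists of a finite directed graph, scaled spaces $U_v,S_v$ for each vertex $v$, and for each edge $e:v\to v'$ smooth maps
$$
(X_e,Y_e,r_e,g_e):B_{U_{v'}}\times B_{S_v}\to U_v\times S_{v'}\times\RR\times\CC
$$
of the variables $(x,y)$. Multiple edges are allowed. All the norms $|\cdot|_k^+$ of these maps are finite, and for some $\kappa\in(0,\frac15]$ and $r_{\min}>0$,
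\begin{equation}\label{e:cross}
\begin{gathered}
\sup|X_e|,\ \sup|Y_e|<1-\kappa,\qquad
\sup\|\partial_xX_e\|,\ \sup\|\partial_yY_e\|<1-4\kappa,\\
\sup\|\partial_yX_e\|,\ \sup\|\partial_xY_e\|<\kappa,\qquad r_e\geq r_{\min}.
\end{gathered}
\end{equation}
A family of cross systems is \emph{bounded} if the graph, the spaces, $\kappa$, and $r_{\min}$ are fixed, and each norm $|\cdot|^+_k$ of the maps is bounded over the family.
\end{defi}

Put $\theta:=1-3\kappa$. An \emph{orbit} along a path $w=(e_1,\dots,e_n)$ is a sequence $(x_j,y_j)$, $0\leq j\leq n$, with
\begin{equation}\label{e:orbit}
x_{j-1}=X_{e_j}(x_j,y_{j-1}),\qquad y_j=Y_{e_j}(x_j,y_{j-1}).
\end{equation}
The right-hand sides are $\theta$-contractions. Hence there is a unique orbit with given $(x_n,y_0)$. This defines the \emph{cross map}
$$
\Phi_w(x_n,y_0):=(x_0,y_n).
$$
For an empty path it is the identity. Linearize~\eqref{e:orbit} in the interior unknowns $(x_j,y_j)$, $0<j<n$. The resulting system has the form identity minus trace class. Let $J_w(x_n,y_0)$ be its determinant, with $J_w=1$ when $n\leq1$.

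A closed path $w$ has a unique orbit with $(x_n,y_n)=(x_0,y_0)$. For this orbit $z_w:=(x_n,y_0)$ is the fixed point of $\Phi_w$. Let $T_w$ be the sum of the $r_{e_j}$ along it, and $g_w$ the product of the $g_{e_j}$. Linearize~\eqref{e:orbit} along this orbit, in variables $(\xi_j,\eta_j)$, and impose $(\xi_n,\eta_n)=\pm(\xi_0,\eta_0)$. We obtain a system $I-Q_w^\pm$ with $Q^\pm_w$ real, of trace class, and of norm at most $\theta$. Put
$$
\Delta_w^\pm:=\det(I-Q_w^\pm)>0.
$$
These numbers are invariant under cyclic rotation of $w$. Eliminating the interior unknowns gives
\begin{equation}\label{e:close}
\Delta^\pm_w=J_w(z_w)\det\big(I\mp D\Phi_w(z_w)\big).
\end{equation}

We attach three determinants to a cross system. For $\bullet\in\{0,+,-\}$,
\begin{equation}\label{e:D}
\begin{gathered}
D_\bullet(\lambda):=\exp\bigg(-\sum_{w\text{ closed}}\frac{\mu_\bullet(w)}{|w|}\,g_we^{-\lambda T_w}\bigg),\\
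\mu_0(w):=\frac1{\Delta^+_w},\qquad
\mu_\pm(w):=\frac12\bigg(\frac{\Delta_w^-}{\Delta_w^+}\pm1\bigg).
\end{gathered}
\end{equation}
Here $|w|\geq 1$ is the number of edges, and closed paths have a base point. Convergence for large $\Re\lambda$ is checked in~\S\ref{s:grow}. Note that $\mu_+-\mu_-=1$.

\begin{lemm}\label{l:poincare}
Assume that all the $U_v$ have the same finite dimension $k$ and that the maps $\partial_xX_e$ are invertible. Then the linearized equations define maps $L_j:(\xi_{j-1},\eta_{j-1})\mapsto(\xi_j,\eta_j)$, and $P_w:=L_n\cdots L_1$ satisfies
$$
\Delta^+_w=(-1)^k\det(I-P_w)\prod_j\det\partial_xX_{e_j},\qquad
\Delta^-_w=\det(I+P_w)\prod_j\det\partial_xX_{e_j}.
$$
\end{lemm}

\begin{proof}
Put $(\alpha_j,\alpha'_j):=(\xi_j,\eta_j)-L_j(\xi_{j-1},\eta_{j-1})$. With the two closing conditions, this substitution has determinant $\det(I\mp P_w)$. In the new variables the linearized equations of the $j$th edge have left-hand sides $-\partial_xX_{e_j}\alpha_j$ and $\alpha'_j-\partial_xY_{e_j}\alpha_j$. This system is block triangular. Its first block is a cyclic shift composed with the maps $-\partial_xX_{e_j}$. The determinant of that block is $(-1)^k\prod_j\det\partial_xX_{e_j}$ in the periodic case. The antiperiodic condition contributes another factor $(-1)^k$.
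\end{proof}

\subsection{Basic properties of the semiflow}

Bounded subsets of $\HH$ are precompact in $\HH_-$. So a map which is smooth near the $\HH_-$-closure of such a set has all its derivatives bounded there. In particular $\varphi^1(\OO)$ is precompact in $\HH_+$.

\begin{lemm}\label{l:isolate}
Given $\varepsilon,L>0$, there is $\varepsilon'>0$ with the following property. If $u$ and $\varphi^t(u)$ lie in $\NN_{\varepsilon'}$, and $\varphi^s(u)\in\OO$ for $1\leq s\leq t$, then $\varphi^s(u)\in\NN_\varepsilon$ for $1\leq s\leq t+L$.
\end{lemm}

\begin{proof}
Take sequences $u_j,t_j,s_j$ violating the claim with $\varepsilon'\to0$. The $s_j$ cannot be bounded, by continuity and invariance of $K$. So assume $s_j\to\infty$. By precompactness of $\varphi^1(\OO)$, a subsequence of the trajectories $s\mapsto\varphi^{s_j+s}(u_j)$ converges to a trajectory in $\overline\OO$ defined for all large negative $s$. If $t_j-s_j\to\infty$, the limit is complete. Otherwise it reaches $K$ and then stays there. In both cases it lies in $K$ by (A3), which is a contradiction.
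\end{proof}

The next lemma is a version of the construction of sections in~\cite{BW}. A \emph{disc} centered at $p\in K$ is a set
$$
\{u\in\HH_-\mid\ell(u)=\ell(p),\ |u-p|_-\leq\rho\},\qquad\ell\in\HH_-^*,
$$
such that $\ell(\dot q)>0$ for each of its points $q\in K$.

\begin{lemm}\label{l:sections}
There are finitely many disjoint discs and $T>1$ such that each trajectory segment in $K$ of length $T-1$ meets one of the concentric discs of half the radius.
\end{lemm}

\begin{proof}
Cover $K$ by finitely many short flow boxes over compact sets $\Sigma_i\subset K$, with $\Sigma_i$ contained in a level set of some $\ell_i\in\HH_-^*$. We arrange that $\ell_i$ has positive derivative along the flow in the $i$th box. It suffices to find disjoint discs whose half-size discs meet the flow line of each $q\in\Sigma_i$ inside that box.

Suppose this has been done for the previous indices. The flow line of $q\in\Sigma_i$ meets the earlier discs at finitely many points. Choose another point on it, and a small disc centered there, in a level set of $\ell_i$, which avoids the earlier discs. The half-size disc meets the flow lines of all points of $\Sigma_i$ near $q$. Both properties persist when the center is moved slightly along the flow line. Take a finite subcover of $\Sigma_i$ and move the centers so that their levels are distinct.
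\end{proof}

Let $\mathsf D$ be the union of these discs. Fix $t_0\in(0,1)$ such that trajectories in $K$ cross $\mathsf D$ at times more than $3t_0$ apart. On the hyperplane of each disc fix a function $c$ with values in $[0,1]$, smooth for $|\cdot|_-$. We take it supported in the open disc and equal to $1$ on the disc of three quarters the radius.

Fix $\beta_1\in(0,\beta)$ and define adapted norms by
$$
\begin{aligned}
|\xi|_p&:=\sup_{t\geq0}e^{\beta_1t}|d\varphi^{-t}\xi|,&&\xi\in E_u(p),\\
|\xi|_p&:=\max\Big(|\xi|,\ \sup_{t\geq t_0}e^{\beta_1t}|d\varphi^t\xi|\Big),&&\xi\in E_s(p).
\end{aligned}
$$
They depend continuously on $p$ and are uniformly equivalent to $|\cdot|$. For $t\geq t_0$, the maps $d\varphi^t|_{E_s}$ and $(d\varphi^t|_{E_u})^{-1}$ have norm at most $e^{-\beta_1t}$. Put $\kappa:=(1-e^{-\beta_1t_0})/5$.

\subsection{Coding by random marks}\label{s:coding}

The construction depends on constants $C_0\ll C_1$ and on a small $\eta>0$, chosen in this order.

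Take a finite set of vertices $v\in K\cap\supp c$. For each of them take a function $\chi_v\geq0$ on the disc containing $v$, smooth for $|\cdot|_-$, such that
$$
\sum_v\chi_v=c\ \text{ near }K\cap\mathsf D,\qquad
K\cap\supp\chi_v\subset\{|u-v|<\eta\}.
$$
This is possible because the three norms induce the same topology on $K$.

Let $U_v:=E_u(v)$ and $S_v:=E_s(v)$, with the norms $|\cdot|_v/(C_1\eta)$. Their scaled structure is inherited from $\HH_\pm$. If $\ell$ defines the hyperplane of $v$, the \emph{chart} of $v$ is the image of $B_{U_v}\times B_{S_v}$ under
$$
(x,y)\mapsto v+x+y-\frac{\ell(x+y)}{\ell(\dot v)}\,\dot v.
$$

Let $\tau\in(0,T+1]$ be a time with $\varphi^\tau(v)\in\mathsf D$. The implicit function theorem gives a smooth function $r_{v,\tau}(z)$, the time near $\tau$ at which the trajectory of $z$ crosses the same hyperplane. It is defined on an $\HH_-$-neighborhood of $v$. The size of this neighborhood and the bounds on the first two derivatives do not depend on $\eta$.

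An edge $e:v\to v'$ is such a time $\tau$ for which $\varphi^\tau(v)$ lies in the disc of $v'$ and $|\varphi^\tau(v)-v'|\leq C_0\eta$. For an edge we put
$$
\begin{gathered}
r_e:=r_{v,\tau},\qquad F_e(z):=\varphi^{r_e(z)}(z),\\
G_e(z):=\chi_{v'}(F_e(z))\prod_{0<\tau'<\tau}\Big(1-c\big(\varphi^{r_{v,\tau'}(z)}(z)\big)\Big).
\end{gathered}
$$
The product is over the earlier times $\tau'$ with $\varphi^{\tau'}(v)\in\mathsf D$.

\begin{lemm}\label{l:crossform}
For $C_1$ large and $\eta$ small, there are maps $X_e,Y_e$ satisfying~\eqref{e:cross} such that, for points $(x,y)$ and $(x',y')$ in the charts of $v$ and $v'$,
$$
F_e(x,y)=(x',y')\iff x=X_e(x',y),\quad y'=Y_e(x',y).
$$
The maps $\partial_xX_e$ are invertible. As functions of $(x',y)$, the maps $X_e,Y_e,r_e,G_e$ have finite norms $|\cdot|^+_k$.
\end{lemm}

\begin{proof}
In the coordinates of the two charts, $|F_e(0)|\leq CC_0/C_1$. As $\eta\to0$, the derivative of $F_e$ on the chart is $o(1)$-close to a block diagonal map. The stable block of that map and the inverse of its unstable block have norm at most $1-5\kappa+o(1)$. The contraction principle therefore solves the unstable component of $F_e(x,y)=(x',y')$ uniquely for $x$, and gives~\eqref{e:cross} and invertibility.

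By (A2), $F_e$ has bounded derivatives from $\HH_-$ to $\HH_+$ on the chart. The projections onto $E_u(v')$ and $\RR\dot v'$ have finite dimensional range in $\HH_+$, so the coordinates of the target chart preserve $\HH_+$. The bounds in $|\cdot|_k^+$ now follow by implicit differentiation.
\end{proof}

Call a trajectory segment \emph{close} if it lies in $\NN_\varepsilon$ together with the preceding unit of time. Here $\varepsilon$ is small and is chosen after $\eta$. Along a close trajectory $u(s)$, mark the crossings of $\supp c$ independently of each other. A crossing at time $s$ receives the label $v$ with probability $\chi_v(u(s))$, and remains unmarked with probability $1-c(u(s))$.

\begin{lemm}\label{l:marks}
The following hold along each close trajectory.

1. The probabilities at each crossing add up to $1$. Each open interval of length $T$ contains a crossing which is marked with probability $1$.

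2. Suppose that $0<s'-s\leq T$ and $\chi_v(u(s))\chi_{v'}(u(s'))\neq0$. Then $u(s)$ and $u(s')$ lie in the charts of $v$ and $v'$, and exactly one edge $e:v\to v'$ has $r_e(u(s))=s'-s$.

3. If $e:v\to v'$ is an edge and $u(s)$ lies in the chart of $v$, then $G_e(u(s))$ is the probability that the first mark after time $s$ occurs at time $s+r_e(u(s))$ and has label $v'$.
\end{lemm}

\begin{proof}
We have $u(s)=\varphi^1(u(s-1))$. So on intervals of bounded length, a close trajectory is $C^1$-near to a trajectory in $K$ when $\varepsilon$ is small. This gives part~1. It also shows that crossings are transversal and more than $2t_0$ apart, and that $\chi_v(u(s))\neq0$ implies $|u(s)-v|<2\eta$.

In part~2, the trajectory of $v$ therefore crosses the disc of $v'$ at a time $\tau=s'-s+O(\eta)$, at distance $O(\eta)$ from $v'$. The constants here do not depend on $C_1$, and we choose $C_0$ to exceed them. The time $\tau$ is unique because the crossings of the trajectory of $v$ are $3t_0$ apart.

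In part~3, recall that $c$ is supported away from the edges of the discs. For small $\eta$, each crossing of $\supp c$ between the times $s$ and $s+r_e(u(s))$ is thus given by exactly one of the functions $r_{v,\tau'}$, $\tau'<\tau$. The remaining factors in $G_e$ equal $1$.
\end{proof}

The periodic orbit of a closed path $w$ gives a closed trajectory $\gamma_w$ of period $T_w$. It stays in $\OO$ when $\eta$ is small, so it lies in $K$. Its linearized Poincar\'e map is conjugate to $P_w$. Let $G_w$ be the product of the $G_e$ along it.

\begin{lemm}\label{l:count}
For each closed trajectory $\gamma$ in $K$,
$$
\sum_{w:\ \gamma_w=\gamma}\frac{G_w}{|w|}=\frac{T^\sharp_\gamma}{T_\gamma}.
$$
\end{lemm}

\begin{proof}
Parametrize $\gamma$ by $\RR/T_\gamma\mathbb Z$ and mark the crossings on this circle at random. By part~1 of Lemma~\ref{l:marks}, a marking of positive probability is nonempty and has gaps at most $T$. By parts~2 and~3, such a marking together with a distinguished mark defines a closed path $w$. Here $|w|$ is the number of marks and $G_w$ is the probability of the marking.

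Each closed path with $\gamma_w=\gamma$ and $G_w\neq0$ arises in this way exactly $T_\gamma/T_\gamma^\sharp$ times, once for each rotation of the circle by a multiple of $T^\sharp_\gamma$. The factor $1/|w|$ cancels the choice of the distinguished mark, and the probabilities add up to $1$.
\end{proof}

\section{Analytic preliminaries}\label{s:an}

Throughout this section we fix a bounded family of cross systems and one of the symbols $\bullet\in\{0,+,-\}$. All constants are uniform over the family.

\subsection{Growing a path at both ends}\label{s:grow}

For a pair of vertices $\alpha=(b,f)$ put
$$
E_\alpha:=U_f\times S_b,\qquad F_\alpha:=U_b\times S_f.
$$
The cross map of a path from $b$ to $f$ sends $B_{E_\alpha}$ to $F_\alpha$.

A \emph{double edge} $\epsilon:\alpha\to\alpha'=(b',f')$ is a pair of edges $e':b'\to b$ and $e:f\to f'$. For $z'=(x',y')\in B_{E_{\alpha'}}$ and $t=(x,y)\in B_{F_\alpha}$, put
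$$
\begin{aligned}
A_\epsilon(z',t)&:=\big(X_e(x',y),\,Y_{e'}(x,y')\big)\in E_\alpha,\\
B_\epsilon(z',t)&:=\big(X_{e'}(x,y'),\,Y_e(x',y)\big)\in F_{\alpha'},\\
h_\epsilon(z',t)&:=\big(g_ee^{-\lambda r_e}\big)(x',y)\cdot\big(g_{e'}e^{-\lambda r_{e'}}\big)(x,y').
\end{aligned}
$$
By~\eqref{e:cross}, the derivatives $\partial_{z'}A_\epsilon$ and $\partial_tB_\epsilon$ have norm at most $1-4\kappa$. The derivatives $\partial_tA_\epsilon$ and $\partial_{z'}B_\epsilon$ have norm at most $\kappa$.

Let $\Phi:B_{E_\alpha}\to B_{F_\alpha}$ be smooth with $\|D\Phi\|\leq1$. The equation $z=A_\epsilon(z',\Phi(z))$ has a unique solution $z=Z_\epsilon(z')$, which depends on $\Phi$. Define the graph transform, and the transform of a scalar function $a$ on $B_{E_\alpha}$, by
\begin{align}
\Gamma_\epsilon\Phi(z')&:=B_\epsilon(z',\Phi(z)),\notag\\
\mathcal A_\epsilon(\Phi)a(z')&:=h_\epsilon(z',\Phi(z))\,\det\big(I-\partial_tA_\epsilon\cdot D\Phi(z)\big)^{-\sigma}\,a(z).\label{e:amp}
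\end{align}
Here $z=Z_\epsilon(z')$, and $\sigma=1$ if $\bullet=0$, while $\sigma=0$ otherwise. The determinant is defined by (F1). Its logarithm is bounded because $\|\partial_tA_\epsilon\cdot D\Phi\|\leq\kappa$.

If $w'=(e',w,e)$, then elimination of the interior unknowns of $w$ gives
\begin{equation}\label{e:grow}
\Phi_{w'}=\Gamma_\epsilon\Phi_w,\qquad
J_{w'}(z')=J_w(z)\det\big(I-\partial_tA_\epsilon\cdot D\Phi_w(z)\big).
\end{equation}
Implicit differentiation gives $\|DZ_\epsilon\|\leq\theta$ and $\|D(\Gamma_\epsilon\Phi)\|\leq\theta$. It also gives the derivative of $\Gamma_\epsilon$ with respect to $\Phi$:
\begin{equation}\label{e:dgamma}
\begin{gathered}
D\Gamma_\epsilon(\Phi)\psi=M_\epsilon\cdot(\psi\circ Z_\epsilon),\\
M_\epsilon:=\partial_tB_\epsilon\,\big(I-D\Phi(z)\,\partial_tA_\epsilon\big)^{-1},\qquad\|M_\epsilon\|\leq\theta.
\end{gathered}
\end{equation}

By~\eqref{e:close} and~\eqref{e:grow}, $|\log\Delta^\pm_w|\leq C|w|$. Hence the series in~\eqref{e:D} converge absolutely and uniformly in a right half-plane, uniformly over the family.

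For $k\geq2$, the $k$th derivative of the function $\Gamma_\epsilon\Phi$ equals
$$
M_\epsilon\,D^k\Phi(z)[DZ_\epsilon,\dots,DZ_\epsilon]
$$
plus terms controlled by the lower derivatives of $\Phi$. We can therefore choose constants $c_2,c_3,\dots$ successively so that the convex sets
$$
\KK_\alpha:=\big\{\Phi\ \big|\ \sup|\Phi|\leq1-\kappa,\ \ \sup\|D\Phi\|\leq1-\kappa,\ \ \sup\|D^k\Phi\|\leq c_k\text{ for }k\geq2\big\}
$$
satisfy $\Gamma_\epsilon\KK_\alpha\subset\KK_{\alpha'}$ and contain the cross maps of all paths of length $1$ and $2$.

For a sequence $\omega$ of $n$ consecutive double edges, write $\Gamma_\omega$, $Z_\omega$, $\mathcal A_\omega$ for the compositions. Then
$$
D\Gamma_\omega(\Phi)\psi=M_\omega\cdot(\psi\circ Z_\omega),\qquad
\mathcal A_\omega(\Phi)a=W_\omega\cdot(a\circ Z_\omega).
$$
Here $M_\omega$ is a product of $n$ factors from~\eqref{e:dgamma}, and $W_\omega$ is a product of $n$ scalar factors from~\eqref{e:amp}.

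\begin{lemm}\label{l:distortion}
Fix $R>0$. There is $\Lambda\geq1$ such that the following hold for $\Phi\in\KK_\alpha$ and $\Re\lambda\geq-R$. The other constants are locally uniform in $\lambda$.

1. For all $n,k\geq1$,
$$
\sup\|D^kZ_\omega\|\leq C_k\theta^n,\qquad
|M_\omega|_k\leq C_kn^k\theta^n,\qquad
\sum_{|\omega|=n}|W_\omega|_k\leq C_kn^k\Lambda^n.
$$

2. For fixed $n\geq1$ and all $k$, we have $|\Gamma_\omega\Phi|^+_k\leq C$ and
$$
\begin{aligned}
|D^j\Gamma_\omega(\Phi)[\psi_1,\dots,\psi_j]|^+_k&\leq C\prod_i|\psi_i|_{k+j-1},&&j\geq1,\\
|D^j\mathcal A_\omega(\Phi)[\psi_1,\dots,\psi_j]a|^+_k&\leq C|a|_{k+j}\prod_i|\psi_i|_{k+j},&&j\geq0.
\end{aligned}
$$
\end{lemm}

\begin{proof}
1. The map $Z_\omega$ is a composition of $n$ maps with Lipschitz constant $\theta$ and uniformly bounded derivatives. Let $k\geq2$, and let $b_j$ bound the $k$th derivative of the composition of the $j$ innermost maps. By induction on $k$ and the chain rule, $b_{j+1}\leq\theta b_j+C\theta^{2j}$. This gives the first bound.

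Each factor of $M_\omega$ and $W_\omega$ thus has uniformly bounded derivatives. In a derivative of order $k$ of the product, at most $k$ factors are differentiated. This gives the other two bounds. For $\Lambda$ we take the number of double edges times a bound, at least $1$, for the scalar factor in~\eqref{e:amp}.

2. The variable $z'$ enters only through $A_\epsilon,B_\epsilon,h_\epsilon$ for the last double edge. These maps have bounded derivatives in directions measured by $|\cdot|_-$, and the values of $B_\epsilon$ are bounded in $F^+_{\alpha'}$ together with all their derivatives. This accounts for the norms $|\cdot|_k^+$.

It remains to count derivatives. At a point $z'$, the value of $\Gamma_\omega\Phi$ involves only the value of $\Phi$ at $z=Z_\omega(z')$. The value of $\mathcal A_\omega(\Phi)a$ involves only $\Phi(z)$, $D\Phi(z)$, and $a(z)$. The variation of $z$ in the direction $\psi$ involves only $\psi(z)$. Hence each differentiation in $\Phi$ costs at most one derivative of the arguments. By~\eqref{e:dgamma}, the first differentiation of $\Gamma_\omega$ costs none.
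\end{proof}

\subsection{The transfer operator}

Consider collections $H=(H_\alpha)$ of complex valued functionals $H_\alpha(\Phi,a)$, linear in $a$. The arguments $\Phi$ and $a$ range over the Fr\'echet spaces of smooth maps on $B_{E_\alpha}$ with all derivatives bounded, subject to $|\Phi|_1<1$. We require $H_\alpha$ to be smooth in the sense of directional derivatives~\cite[Part~I]{Ha}. The maps $\Gamma_\epsilon$ and $\mathcal A_\epsilon$ are smooth in this sense. Define
$$
(\LL_\lambda H)_\alpha(\Phi,a):=\sum_{\epsilon:\alpha\to\alpha'}H_{\alpha'}\big(\Gamma_\epsilon\Phi,\mathcal A_\epsilon(\Phi)a\big).
$$
Fix an integer $q\geq1$, put $k_p:=q+2p$, and set
$$
\|H\|:=\max_\alpha\max_{0\leq p\leq q}\ \sup\Big\{\big|D^pH_\alpha(\Phi)[\psi_1,\dots,\psi_p;a]\big|\ \Big|\ \Phi\in\KK_\alpha,\ |\psi_i|_{k_p}\leq1,\ |a|_{k_p}\leq1\Big\}.
$$
The derivatives are taken in $\Phi$. Let $\BB$ be the completion of the space of collections with finite seminorm, modulo those with seminorm zero. The same space $\BB$ serves for all systems in the family.

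The following estimate is the core of the paper.

\begin{lemm}\label{l:main}
Fix $R>0$ and take $q$ with $\Lambda\theta^q<1$.

1. $\LL_\lambda$ is an entire family of bounded operators on $\BB$, locally bounded in $\lambda$, and $\|\LL_\lambda\|\to0$ as $\lambda\to+\infty$ along the real axis.

2. For each $\lambda$ with $\Re\lambda>-R$ there are $n$, $C$, and finitely many bounded linear functionals $l_i$ on $\BB$, the same for all systems in the family, such that
\begin{equation}\label{e:main}
\|\LL^n_\lambda H\|\leq\tfrac12\|H\|+C\max_i|l_i(H)|.
\end{equation}
\end{lemm}

\begin{proof}
Let $p\leq q$, $\Phi\in\KK_\alpha$, and $|\psi_i|_{k_p},|a|_{k_p}\leq1$. By the chain rule, $D^p(\LL^n_\lambda H)(\Phi)[\psi_1,\dots,\psi_p;a]$ is a sum over $\omega$ of terms
\begin{equation}\label{e:term}
D^iH(\Gamma_\omega\Phi)\big[D^{j_1}\Gamma_\omega[\cdots],\dots,D^{j_i}\Gamma_\omega[\cdots];\ D^{j_0}\mathcal A_\omega[\cdots]a\big].
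\end{equation}
Here $j_0\geq0$, $j_1,\dots,j_i\geq1$, and $j_0+\dots+j_i=p$, and the $\psi$'s are distributed among the brackets. Since $j_0\leq p-i$ and $j_l-1\leq p-i$, part~2 of Lemma~\ref{l:distortion} bounds all the arguments in~\eqref{e:term} in the norm $|\cdot|^+_k$ with
\begin{equation}\label{e:index}
k=k_p-(p-i)=k_i+(p-i).
\end{equation}
In particular $\LL_\lambda$ is bounded. The parameter $\lambda$ enters only through $h_\epsilon$. This function is entire in $\lambda$ with values in each $|\cdot|^+_k$, and tends to zero in these norms as $\lambda\to+\infty$. This proves part~1.

For part~2, call a term \emph{compact} if it has the form $D^iH(\Gamma_\omega\Phi)[\cdots]$ with $i<q$, and its arguments range over a set precompact for $|\cdot|_{k_i}$. We separate three cases.

\noindent\textbf{Case 1}: $i<p$. By~\eqref{e:index} and (F2), the term~\eqref{e:term} is compact.

\noindent\textbf{Case 2}: $i=p=q$. The term is
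\begin{equation}\label{e:principal}
D^pH(\Gamma_\omega\Phi)\big[M_\omega(\psi_1\circ Z_\omega),\dots,M_\omega(\psi_p\circ Z_\omega);\ W_\omega(a\circ Z_\omega)\big].
\end{equation}
Each $M_\omega$ contributes a factor $\theta^n$. By part~1 of Lemma~\ref{l:distortion}, the sum of these terms over $\omega$ is at most
\begin{equation}\label{e:small}
Cn^C(\Lambda\theta^q)^n\|H\|,
\end{equation}
with $C$ independent of $n$.

\noindent\textbf{Case 3}: $i=p<q$. The term is again~\eqref{e:principal}. Put $k=k_p\geq q$. Write each of the functions $\psi_1,\dots,\psi_p,a$ as its Taylor polynomial of degree $k-1$ at $Z_\omega(0)$ plus a remainder $\rho$. The image of $Z_\omega$ lies within $\theta^n$ of $Z_\omega(0)$. On this image $\|D^j\rho\|\leq C\theta^{n(k-j)}$ for $j\leq k$. All derivatives of $Z_\omega$ are $O(\theta^n)$, so the chain rule gives
$$
|\rho\circ Z_\omega|_k\leq C\theta^{nk}\leq C\theta^{nq}.
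$$
Expand~\eqref{e:principal} by multilinearity. The terms containing a remainder add up to at most~\eqref{e:small}. In the remaining term all the functions are polynomials with bounded coefficients. By part~2 of Lemma~\ref{l:distortion} its arguments are bounded in every norm $|\cdot|_l^+$, so this term is compact.

Fix $n$ so large that the contributions of the form~\eqref{e:small} add up to at most $\frac14\|H\|$. There remains a bounded number of compact terms. Let $\delta>0$. In each of them, replace the arguments by elements of a finite $\delta$-net for $|\cdot|_{k_i}$ consisting of smooth functions with bounded derivatives. The error is $O(\delta)\|H\|$.

Next, $\Gamma_\omega\Phi$ ranges over a subset of $\KK_{\alpha'}$ which is precompact for $|\cdot|_{k_{i+1}}$, by Lemma~\ref{l:distortion} and (F2). Since $i<q$ and $\KK_{\alpha'}$ is convex, the norm $\|H\|$ controls $D^{i+1}H$ along segments in $\KK_{\alpha'}$. With the finitely many arguments now fixed, we may thus replace $\Gamma_\omega\Phi$ by an element of a finite net, again with error $O(\delta)\|H\|$.

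Each compact term has become one of finitely many fixed functionals $l_i(H)$. All the precompact sets above are common to the family. Taking $\delta$ small gives~\eqref{e:main}.
\end{proof}

\section{Properties of the determinants}\label{s:det}

The main result of this section is the following.

\begin{theo}\label{t:cross}
For every cross system the functions $D_0,D_+,D_-$ are entire. For a bounded family of cross systems they are locally uniformly bounded on $\CC$.
\end{theo}

The spaces $U_v$ are allowed to be infinite dimensional here.

\subsection{An a priori bound}

We first express $D_\bullet'/D_\bullet$ through $\LL_\lambda$. Let $\alpha=(b,b)$, so that $E_\alpha=F_\alpha$. Suppose that $\Phi\in\KK_\alpha$ has finite norms $|\cdot|^+_k$, and let $z$ be its fixed point. Put
$$
H^\flat_\alpha(\Phi,a):=a(z)\cdot
\begin{cases}
\det(I-D\Phi(z))^{-1},&\bullet=0,\\[2pt]
\dfrac12\bigg(\dfrac{\det(I+D\Phi(z))}{\det(I-D\Phi(z))}\pm1\bigg),&\bullet=\pm.
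\end{cases}
$$
For $\alpha=(b,f)$ with $b\neq f$, put $H_\alpha^\flat:=0$.

The functional $H^\flat$ is defined only when $D\Phi$ is of trace class, but $H_\lambda:=\LL_\lambda H^\flat$ is defined for all $\Phi$ with $|\Phi|_1<1$. By (F1), the $i$th derivative of $H^\flat$ is controlled by the norms $|\cdot|^+_{i+1}$ of its arguments. By~\eqref{e:index} and $k_i\geq i+1$, it follows that $H_\lambda\in\BB$. Moreover $H_\lambda$ is entire in $\lambda$ and locally bounded, uniformly over a bounded family.

\begin{lemm}\label{l:logder}
There are finitely many pairs $(\Phi_j,a_{j,\lambda})$, with $\Phi_j\in\KK_{\alpha_j}$, and a function $\varrho(\lambda)$ such that for large real $\lambda$,
\begin{equation}\label{e:logder}
\frac{D_\bullet'(\lambda)}{D_\bullet(\lambda)}=\varrho(\lambda)+\sum_j\big((I-\LL_\lambda)^{-1}H_\lambda\big)_{\alpha_j}(\Phi_j,a_{j,\lambda}).
\end{equation}
The functions $\varrho$ and $a_{j,\lambda}$ are entire in $\lambda$ and locally bounded, the latter in each norm $|\cdot|_k$, uniformly over a bounded family.
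\end{lemm}

\begin{proof}
Differentiating~\eqref{e:D} produces the factor $T_w/|w|$. By cyclic invariance we may replace it by the value of $r_e$ on the edge number $\lfloor|w|/2\rfloor+1$ of $w$. Let $\varrho$ be the contribution of the closed paths with $|w|\leq2$.

Every longer path is obtained from a unique central path $w_j$ of length $1$ or $2$ by adding $n\geq1$ double edges. The distinguished edge is the last edge of $w_j$. Let $\Phi_j$ be the cross map of $w_j$. Let $a_{j,\lambda}$ be the product of $J_{w_j}^{-\sigma}$, of the weights $g_ee^{-\lambda r_e}$ along $w_j$, and of $r_e$ on the last edge. By~\eqref{e:close} and~\eqref{e:grow}, the closed paths obtained in this way contribute
$$
(\LL^n_\lambda H^\flat)_{\alpha_j}(\Phi_j,a_{j,\lambda})=(\LL_\lambda^{n-1}H_\lambda)_{\alpha_j}(\Phi_j,a_{j,\lambda}).
$$
Now sum over $n$ and $j$.
\end{proof}

\begin{lemm}\label{l:normal}
Consider a bounded family of cross systems for each of which $D_\bullet$ is entire. Then these functions are locally uniformly bounded on $\CC$.
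\end{lemm}

\begin{proof}
It suffices to show that each sequence in the family, indexed by $N$, has a subsequence which is bounded on a given disc $\{|\lambda|\leq R_0\}$. Increase $R_0$ so that the series~\eqref{e:D} are uniformly bounded for $\Re\lambda\geq R_0$. Apply Lemma~\ref{l:main} with $R=R_0+2$.

Fix a nonprincipal ultrafilter on the indices. Let $\widehat\BB$ be the ultrapower of $\BB$. This is the Banach space of bounded sequences $(H_N)$, with the norm $\lim\|H_N\|$ taken along the ultrafilter, modulo null sequences. The operators $\LL_{N,\lambda}$ define an entire family $\widehat\LL_\lambda$ on $\widehat\BB$. This family inherits~\eqref{e:main}, with the functionals $(H_N)\mapsto\lim l_i(H_N)$. Since $I-\widehat\LL^n_\lambda$ is a bounded operator times $I-\widehat\LL_\lambda$, we get for $\Re\lambda>-R$
$$
\|H\|\leq C\|(I-\widehat\LL_\lambda)H\|+C\max_i|l_i(H)|,\qquad H\in\widehat\BB.
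$$
Thus $I-\widehat\LL_\lambda$ has finite dimensional kernel and closed range. It is invertible for large real $\lambda$, and the index of semi-Fredholm operators is locally constant~\cite[Chapter~IV]{Ka}. So it is Fredholm of index zero throughout the half-plane. By analytic Fredholm theory it is invertible outside a discrete set $\Sigma$. The same argument shows that each $I-\LL_{N,\lambda}$ is Fredholm of index zero, with meromorphic inverse.

Choose a circle $\mathcal C=\{|\lambda|=R_1\}$ with $R_0<R_1<R_0+1$ which avoids $\Sigma$. For $\lambda\in\mathcal C$, the operators $I-\LL_{N,\lambda}$ are bounded below by a fixed constant for a set of $N$ in the ultrafilter. Otherwise almost null unit vectors would produce an element of the kernel of $I-\widehat\LL_\lambda$. Having index zero, these operators are invertible. They are also uniformly Lipschitz in $\lambda$, and $\mathcal C$ is compact. Hence $(I-\LL_{N,\lambda})^{-1}$ is uniformly bounded on $\mathcal C$ for infinitely many $N$.

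Both sides of~\eqref{e:logder} are meromorphic in the half-plane, so the identity holds there. Therefore the logarithmic derivatives are uniformly bounded on $\mathcal C$ along this subsequence. The determinants are bounded at the point $R_1\in\mathcal C$. Integrating along $\mathcal C$ bounds them on the whole circle, and the maximum principle bounds them inside.
\end{proof}

We use Lemma~\ref{l:normal} through the following consequence of Vitali's theorem.
\begin{quote}
$(*)$ Suppose that a bounded sequence of cross systems has entire determinants, and that each term of the series~\eqref{e:D} converges to the corresponding term for a limiting cross system. Then the limiting determinants are entire, and the convergence is locally uniform on $\CC$.
\end{quote}

\subsection{Proof of Theorem~\ref{t:cross}}

By Lemma~\ref{l:normal}, we only need to show that the determinants are entire. The finite dimensional input is the following theorem of Dyatlov--Guillarmou.

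\begin{prop}[\cite{DG,DG2}]\label{p:DG}
Consider a compact locally maximal hyperbolic set, without fixed points, of a smooth flow on a finite dimensional manifold. Suppose that near this set the flow is lifted to a smooth flow of linear isomorphisms of a complex vector bundle, with monodromy $\alpha_\gamma$ along $\gamma$. Then
$$
\exp\bigg(-\sum_\gamma\frac{T^\sharp_\gamma}{T_\gamma}\,\frac{e^{-\lambda T_\gamma}\tr\alpha_\gamma}{|\det(I-P_\gamma)|}\bigg)
$$
extends to an entire function.
\end{prop}

Indeed, by~\cite[Theorem~4]{DG} the logarithmic derivative is meromorphic, with simple poles and positive integer residues. The convex neighborhood required there is provided in~\cite{DG2}. The convention of~\cite{DG} for $P_\gamma$ differs from ours by an inverse transpose, which amounts to twisting by a density bundle.

\noindent\textbf{Step 1}: all the spaces are finite dimensional.

Adding coordinates on which nothing depends, and in which $X_e,Y_e$ have zero components, does not change $\Delta_w^\pm$. So we may assume that $U_v=\RR^k$ and $S_v=\RR^l$ for all $v$, with $k,l\geq1$ and with norms depending on $v$. We may also assume that the weights never vanish. To arrange this, replace each edge by two parallel copies with weights $g_e+C$ and $-C$, where $C$ is large. This does not change~\eqref{e:D}.

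Now double the variables. For small $\delta\geq0$ put
$$
\begin{aligned}
X^\delta_e(x,\tilde x,y,\tilde y)&:=\big(X_e(x,y)+\delta\tilde x,\ \delta(x+b_e)\big),\\
Y^\delta_e(x,\tilde x,y,\tilde y)&:=\big(Y_e(x,y)+\delta\tilde y,\ \delta(y+b'_e)\big),
\end{aligned}
$$
and keep $r_e,g_e$. The constant vectors $b_e\in\RR^k$ and $b'_e\in\RR^l$ are chosen far apart for distinct edges. The inequalities~\eqref{e:cross} are strict, so we obtain a bounded family of cross systems. For $\delta=0$ the determinants are the original ones. By $(*)$ it suffices to treat $\delta>0$.

For $\delta>0$, the maps
$$
(x,\tilde x,y,\tilde y)\mapsto(X_e^\delta,y,\tilde y),\qquad
(x,\tilde x,y,\tilde y)\mapsto(x,\tilde x,Y^\delta_e)
$$
are open embeddings, since each can be inverted explicitly. So the edge $e$ defines a diffeomorphism from the image of the first map onto the image of the second. The choice of $b_e$ makes the domains of these diffeomorphisms disjoint, and the choice of $b'_e$ makes their ranges disjoint. Together they form one diffeomorphism $F$ between open subsets of the disjoint union, over the vertices, of the products of unit balls.

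The maximal invariant set of $F$ consists of the orbits of bi-infinite paths and is compact. By~\eqref{e:cross}, the cones $\{|\eta|\leq|\xi|\}$ are invariant and expanded under $dF$, and the complementary cones are invariant and expanded under $dF^{-1}$. So this set is hyperbolic.

Suspend $F$ with the roof function $r_e$. The result is a smooth flow with a compact locally maximal hyperbolic set. Its closed trajectories correspond to closed paths up to rotation, and the sum of $1/|w|$ over the paths representing $\gamma$ is $T_\gamma^\sharp/T_\gamma$. Every smooth cocycle of invertible matrices over $F$ suspends to a lift of the flow to a vector bundle.

The unstable dimension $2k$ is even and $\Delta^+_w>0$. So Lemma~\ref{l:poincare} gives
$$
\mu_0(w)=\frac{\prod_j|\det\partial_xX^\delta_{e_j}|^{-1}}{|\det(I-P_w)|},\qquad
\mu_\pm(w)=\frac{\tr\wedge^\pm P_w\cdot\prod_j\sgn\det\partial_xX^\delta_{e_j}}{|\det(I-P_w)|}.
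$$
Here $\partial_x$ refers to the doubled variable, and $\wedge^+$ and $\wedge^-$ are the even and odd parts of the exterior algebra. Apply Proposition~\ref{p:DG} to the cocycles
$$
g_e\,|\det\partial_xX_e^\delta|^{-1}\qquad\text{and}\qquad g_e\,(\sgn\det\partial_xX^\delta_e)\,\wedge^\pm dF.
$$
This shows that $D_0$ and $D_\pm$ are entire.

\noindent\textbf{Step 2}: the general case.

For each $E$ among the $U_v,S_v$, take finite rank orthogonal projections $\Pi_N$ in $E^+$ converging strongly to the identity. Then $\Pi_N-I\to0$ in the Hilbert--Schmidt norm of maps $E^+\to E$.

Replace $X_e,Y_e$ by $\Pi_NX_e,\Pi_NY_e$. For large $N$ this is a bounded sequence of cross systems. Their periodic orbits and the ranges of the operators $Q_w^\pm$ lie in finite dimensional subspaces. Restricting to these subspaces does not change the determinants, which are therefore entire by Step~1.

For each fixed $w$, the periodic orbit converges as $N\to\infty$. The operators $Q^\pm_w$ converge in trace norm, by (F1) and the convergence of $\Pi_N$. So $(*)$ applies and the proof is complete.\qed

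\section{Zeta functions and correlations}\label{s:proofs}

We now apply Theorem~\ref{t:cross} to the coding of~\S\ref{s:coding}. Fix a Lebesgue measure on each $U_v$, so that $|\det\partial_xX_e|$ is a well defined positive function.

\subsection{Proofs of Theorems~\ref{t:det}, \ref{t:zeta}, and~\ref{t:approx}}

For $z$ in the chart of the initial vertex of $e$, put
$$
V_e(z):=\int_0^{r_e(z)}V(\varphi^{1+t}(z))\,dt.
$$
Because of the shift by one unit of time, (A2) shows that $V_e$ has finite norms $|\cdot|^+_k$. The sum of the $V_e$ along a closed path $w$ is $\int_{\gamma_w}V$.

\begin{proof}[Proof of Theorem~\ref{t:det}]
Take the cross system of Lemma~\ref{l:crossform} with the weights $g_e=G_ee^{-V_e}|\det\partial_xX_e|$. By Lemma~\ref{l:poincare},
$$
g_w\,\mu_0(w)=\frac{G_w\,e^{-\int_{\gamma_w}V}}{|\det(I-P_{\gamma_w})|}.
$$
By Lemma~\ref{l:count}, the series~\eqref{e:d} converges absolutely for large $\Re\lambda$ and $d_V=D_0$. This function is entire by Theorem~\ref{t:cross}.
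\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zeta}]
Take $g_e=G_ee^{-V_e}$. Since $\mu_+-\mu_-=1$, Lemma~\ref{l:count} gives for large $\Re\lambda$
$$
\frac{D_+(\lambda)}{D_-(\lambda)}=\exp\bigg(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}e^{-\lambda T_\gamma-\int_\gamma V}\bigg)=\zeta_V(\lambda).
$$
Both $D_+$ and $D_-$ are entire by Theorem~\ref{t:cross}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:approx}]
Keep the discs, cutoffs, charts, and edges of~\S\ref{s:coding}. Define $r_e,F_e,G_e,V_e$ using $\varphi_N$ in place of $\varphi$. The charts are precompact in $\HH_-$ and the inequalities~\eqref{e:cross} are strict. So for large $N$ we obtain cross systems whose data converge to those of $\varphi$ in every norm $|\cdot|^+_k$. Their closed paths give closed trajectories of $\varphi_N$ in $\OO$.

Conversely, a sequence of complete trajectories of $\varphi_N$ in $\OO$ has a subsequence converging to a complete trajectory of $\varphi$ in $\overline\OO$. This limit lies in $K$. Hence for large $N$ all closed trajectories of $\varphi_N$ in $\OO$ are $C^1$-near to trajectories in $K$ on intervals of bounded length. The proofs of Lemmas~\ref{l:marks} and~\ref{l:count} then apply to them.

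Thus $d_{V,N}$ is the determinant $D_0$ of the $N$th system. It is entire by Theorem~\ref{t:cross}, and the convergence follows from $(*)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cor}}

We use the cross system with weights $g_e=G_e|\det\partial_xX_e|$, for which $D_0=d$. The idea is to add one edge leading from the end of a trajectory back to its beginning.

By Lemma~\ref{l:isolate}, we may take the supports of $a$ and $f$ so small that the following holds. If $x\in\supp a\cap S_t$ and $f(\varphi^t(\iota(x)))\neq0$, then the trajectory of $\iota(x)$ is close on the time interval $[2,t+T+1]$.

By (A4), the space $d\varphi^t\,d\iota(0)\RR^m$ approaches $E_u$, modulo the flow direction, as $t\to\infty$. Choose a large time $t_1>3$ at which $\varphi^{t_1}(p)$ lies in one of the half-size discs. For $x$ near $0$, the trajectory of $\iota(x)$ crosses that disc at a time $t_1(x)$ near $t_1$. The crossing points form an embedded $m$-disc on which $c=1$.

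Consider a vertex $v$ with $\varphi^{t_1}(p)\in\supp\chi_v$. In the chart of $v$, a small piece of this $m$-disc is a graph $y_0=\Psi_v(x_0)$ of slope less than $\kappa/2$, provided $\eta$ is small and $t_1$ is large. Cutting off the nonlinear part of $\Psi_v$, we extend it to $B_{U_v}$ with slope less than $\kappa$ and with $\sup|\Psi_v|<1-\kappa$. Shrink $\supp a$ so that its image lies in these pieces and avoids the supports of the other $\chi_v$. Write the image of the density $a\,dx$, multiplied by $\chi_v$, as $a_v(x_0)\,dx_0$. Express $t_1(x)$ as a function $t_v(x_0)$, and extend it smoothly to $B_{U_v}$ with $t_v\geq3$ and bounded derivatives.

The times $t<t_1(x)+1$ contribute an entire function to the Laplace transform of $C$. For $t\geq t_1(x)+1$, mark the crossings of the trajectory from time $t_1(x)$ on, and stop at the first mark after time $t-1$. By Lemma~\ref{l:marks}, each outcome is a path $(e_1,\dots,e_n)$ starting at some $v$, with $n\geq1$ and
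$$
t=t_v+r_{e_1}+\dots+r_{e_{n-1}}+1+\tau r_{e_n},\qquad0\leq\tau<1.
$$
The probability of this outcome is $\chi_v\prod_jG_{e_j}$, and these probabilities add up to $1$. Conversely, an orbit along such a path gives a trajectory which stays in $\OO$ up to time $t$. We can therefore write the rest of the Laplace transform as a sum over paths of integrals in $(x_0,\tau)$, with $dt=r_{e_n}d\tau$.

In each integral we change variables from $x_0$ to $x_*:=x_n$. The correspondence is one-to-one, and $x_*$ ranges over a unit ball. Eliminating the variables from left to right, starting from $y_0=\Psi_v(x_0)$, gives the Jacobian
\begin{equation}\label{e:jac}
\bigg|\det\frac{\partial x_0}{\partial x_*}\bigg|=\frac1{\Delta}\prod_{j=1}^n|\det\partial_xX_{e_j}|.
\end{equation}
Here $\Delta$ is the determinant of the linearization of~\eqref{e:orbit} with the boundary conditions $y_0=\Psi_v(x_0)$ and $x_n=x_*$.

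Now fix the first vertex $v$, the last edge $e$, and the parameters $x_*,\tau$. Add to the graph an edge $e_*$ from the initial vertex of $e$ to $v$, with
$$
\begin{gathered}
X_{e_*}(x,y):=X_e(x_*,y),\qquad Y_{e_*}(x,y):=\Psi_v(x),\\
r_{e_*}(x,y):=t_v(x)+1+\tau r_e(x_*,y),\\
g_{e_*}(x,y):=a_v(x)\,g_e(x_*,y)\,r_e(x_*,y)\,f\big(\varphi^{1+\tau r_e(x_*,y)}(z)\big).
\end{gathered}
$$
In the last line $z$ is the point with chart coordinates $(X_e(x_*,y),y)$. As $x_*$ and $\tau$ vary, these data form a bounded family of cross systems. Denote their determinants $D_0$ by $d_{v,e}(\lambda;x_*,\tau)$.

For the closed path $w=(e_1,\dots,e_{n-1},e_*)$, the number $\Delta^+_w$ is exactly the determinant $\Delta$ in~\eqref{e:jac}. Let $C_{v,e}(\lambda;x_*,\tau)$ be the sum of $g_we^{-\lambda T_w}/\Delta_w^+$ over all closed paths of this form, with $e_1,\dots,e_{n-1}$ in the original graph. We have shown that for large $\Re\lambda$, up to an entire function,
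\begin{equation}\label{e:laplace}
\int_1^\infty e^{-\lambda t}C(t)\,dt=\sum_{v,e}\int_0^1\!\!\int C_{v,e}(\lambda;x_*,\tau)\,dx_*\,d\tau.
\end{equation}

The map $X_{e_*}$ does not depend on $x$, and $Y_{e_*}$ does not depend on $y$. Moreover $g_{e_*}e^{-\lambda r_{e_*}}$ is a function of $x$ times a function of $y$. So a closed path using $e_*$ exactly $j$ times splits into $j$ independent pieces, and $g_we^{-\lambda T_w}/\Delta^+_w$ is the product of their contributions. Such paths contribute $C_{v,e}^j/j$ to the series~\eqref{e:D}. Hence
$$
d_{v,e}=d\cdot(1-C_{v,e}),\qquad\text{that is,}\qquad d\cdot C_{v,e}=d-d_{v,e}.
$$
By Theorem~\ref{t:cross}, the right-hand side is entire in $\lambda$ and locally bounded, uniformly in $x_*$ and $\tau$. By $(*)$ it is continuous in these parameters. Multiplying~\eqref{e:laplace} by $d$ and integrating finishes the proof.\qed

\section{Examples}\label{s:ex}

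\subsection{A basic example}\label{s:basic}

Take a planar flow which near the unit circle has the form $\dot\vartheta=1$, $\dot\rho=\rho-1$ in polar coordinates. Form its product with the Dirichlet heat equation $u_t=u_{xx}$ on $(0,\pi)$. Assumptions (A1)--(A4) hold, with $K$ the unit circle times $\{u=0\}$ and with three consecutive integer Sobolev spaces of the Dirichlet Laplacian.

The primitive closed trajectory has period $2\pi$. Its multipliers are $e^{2\pi}$ and $e^{-2\pi j^2}$, $j\geq1$. Expanding the determinants in geometric series gives
$$
d(\lambda)=\prod_{n_0,n_1,n_2,\ldots}\Big(1-\exp\Big(-2\pi\Big(\lambda+1+n_0+\sum_{j\geq1}n_jj^2\Big)\Big)\Big).
$$
The product is over finitely supported sequences of nonnegative integers. The resonances are the numbers
$$
-1-n_0-\sum_{j\geq1}n_jj^2+ik,\qquad k\in\mathbb Z.
$$
The number of them in $[-R,0]$, counted with multiplicity, grows faster than any power of $R$. For a single hyperbolic closed orbit in finite dimensions it grows at most polynomially.

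\subsection{Semilinear parabolic equations}\label{s:parabolic}

On a closed manifold of dimension $n$, consider an equation
$$
\partial_tu+\mathsf Au=\mathsf N(u).
$$
Here $\mathsf A\geq0$ is a self-adjoint elliptic operator of order $\nu\geq2$, and $\mathsf N$ is a smooth map $H^s\to H^{s-\nu+1}$ for each $s\geq s_0$. By the standard theory~\cite[Chapter~3]{He}, the solutions form a local semiflow on each $H^s$, $s\geq s_0$, which is smooth in $(t,u)$ for $t>0$. Duhamel's formula shows that it is smooth into $H^{s+1/2}$. By composition it is smooth into every Sobolev space.

So (A1) and (A2) hold with
$$
\HH_-=H^{s_0},\qquad\HH=H^{s_0+j},\qquad\HH_+=H^{s_0+2j},\qquad j>n/2.
$$
The same is true after restriction to a closed invariant subspace.

This covers reaction--diffusion systems with smooth nonlinearity and the Kuramoto--Sivashinsky equation
$$
u_t+u_{xxxx}+u_{xx}+uu_x=0
$$
on the circle. The latter may be restricted to odd functions to remove the translation symmetry, as in~\cite{CCP}. It also covers the Navier--Stokes equations
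$$
\partial_tu-\mu\Delta u=-\mathbb P(u\cdot\nabla u)+F,\qquad\operatorname{div}u=0,\qquad\mu>0,
$$
on a torus of any dimension, where $\mathbb P$ is the Leray projection and $F$ is a smooth, divergence free, time independent force. Global regularity is not needed, since only strong solutions near $K$ enter.

Theorems~\ref{t:det}--\ref{t:approx} therefore apply to every locally maximal hyperbolic set of these equations in the sense of (A3)--(A4).

\end{document}
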